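# Boundary charges in the Thomson problem for flat conductors and Riesz potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$-point configurations of minimal energy for the interaction $|x|^{-s}$, $s=n-2a$, $0<a<1$, in the closure of a bounded domain $\Omega\subset\mathbb R^n$, $n\ge2$. The basic example is that of Coulomb charges on a conducting disc, where computations have long indicated that the number of charges lying exactly on the rim grows like $N^{2/3}$. We prove this order of growth. In general, the number of points on $\partial\Omega$ is $O(N^{(n-1)/(n-a)})$ for every Lipschitz domain, and it has exactly this order for all convex domains and all piecewise $C^2$ Lipschitz domains.

For smooth domains we moreover obtain the optimal separation and covering scales up to the boundary, and show that the boundary points by themselves fill $\partial\Omega$ with spacing of order $N^{-1/(n-a)}$. Finally, for $\sqrt{n(n-2)}<s\le n-1$ we expand the minimal energy to three terms with a power-saving remainder. For a flat conductor in $\mathbb R^3$ the three powers are $N^2$, $N^{3/2}$ and $N^{4/3}$.

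## 0. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded domain, $n\ge 2$, and let $s=n-2a$ with $0<a<1$. The energy of a finite set $X$ is
$$E(X)=\sum_{x,y\in X,\ x\ne y}|x-y|^{-s}.\tag{0.1}$$
Its minimum over the $N$-point subsets of $\overline\Omega$ is denoted $E_N$, and the minimizers are called *Fekete sets*. For $n=2$, $s=1$, this is the Thomson problem for equal charges on a flat conducting plate.

When $s\le n-2$, superharmonicity forces all the points to the boundary. Berezin [B85] observed that this fails on a disc from $N=12$ on. In the limit $N\to\infty$ the points are distributed according to the equilibrium measure $\mu$, which has no mass on the rim at all. The macroscopic theory therefore does not say how many charges remain there. Numerically, Worley [W06] found the number to be close to $2.79N^{2/3}$, and supported the exponent by a cell model. The same law appears in Cerkaski, Nazmitdinov and Puente [CNP15], and it serves as an input in recent large computations, see Amore and Zarate [AZ23] and Lavrov and Nikonov [LN26]. We have found no proof in the literature.

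Write $d(x)=\operatorname{dist}(x,\partial\Omega)$, and
$$\delta_N=N^{-1/(n-a)},\qquad \ell_N(x)=N^{-1/n}(\delta_N+d(x))^{a/n}.\tag{0.2}$$
For smooth $\Omega$ one has $\mu=\varphi\,d^{-a}$, and the boundary value of $\varphi$ governs all our results. We treat three questions.

**1)** The *number of boundary charges*. Theorem 3.4 shows that Fekete sets satisfy, for large $N$,
$$cN^{\frac{n-1}{n-a}}\le \#(X\cap\partial\Omega)\le CN^{\frac{n-1}{n-a}}.\tag{0.3}$$
The upper bound holds for all Lipschitz domains. The lower bound holds as soon as some open piece of the boundary satisfies a uniform exterior ball condition, and the points are then found in that piece. For Coulomb charges on a disc, on any convex plate or on any polygon, the order is $N^{2/3}$. We do not prove that the ratio to $N^{2/3}$ converges.

**2)** The *microscopic distribution up to the boundary*. For smooth $\Omega$, Theorem 4.4 shows that both the separation and the covering distance near $x$ are of order $\ell_N(x)$, and that every point of $\partial\Omega$ is within $C\delta_N$ of $X\cap\partial\Omega$. On a disc, all gaps between consecutive rim charges are thus of order $N^{-2/3}$. Optimal separation at a fixed distance from the boundary is due to Hardin, Reznikov, Saff and Volberg [HRSV19]. Our separation arguments are versions of the maximum principle method of Dahlberg [D78], [HRSV19] and Petrache and Serfaty [PS17], the last going back to Lieb. The emphasis here is on the two covering statements.

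**3)** The *third term of the energy*. With $q=1+s/n$ and $p=2-1/(n-a)$, Theorem 6.4 gives for smooth $\Omega$ and $\sqrt{n(n-2)}<s\le n-1$:
$$E_N=WN^2+e\,N^{q}\int_\Omega\mu^{q}\,dx+b\,N^{p}\int_{\partial\Omega}\varphi^{p}\,dS+O(N^{p-\eta}).\tag{0.4}$$
Here $W$ is the energy of $\mu$, $\eta>0$, and $e,b$ depend only on $n,s$. Second-order terms were obtained in [PS17] for confining potentials with bounded equilibrium density. For the disc, the $N^{3/2}$ term was predicted by Mughal and Moore [MM07], and numerical fits such as those in [W06] continue with a term of order $N$. To reach the order $N^{4/3}$ we need additivity of the energy up to errors of nearly surface order. Additivity estimates have been obtained by screening in Armstrong and Serfaty [AS21] and Peilen and Serfaty [PS25]; we use pointwise bounds on the potential instead. No crystallization is assumed.

*Plan of the paper:* Section 1 explains the exponents. Section 2 collects the potential theory we need and describes $\mu$ near the boundary. Section 3 proves (0.3). Section 4 gives pointwise bounds on the potential, and deduces separation and covering. Section 5 establishes additivity for the jellium energy, and Section 6 proves (0.4).

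## 1. A simple explanation of the exponents

This section is motivation only, and is not used in the proofs.

### 1.1 The boundary scale

Since $\mu$ behaves like $d^{-a}$, a ball of radius $r$ centered on $\partial\Omega$ should hold about $Nr^{n-a}$ points. This number equals $1$ for $r=\delta_N$. The layer $\{d<\delta_N\}$ should therefore contain about $\delta_N^{1-n}$ points, each with a short-range energy of order $\delta_N^{-s}$. The total, $\delta_N^{1-n-s}=N^p$, is the size of the third term in (0.4).

### 1.2 The force on the wall

The count above does not place any point exactly on $\partial\Omega$. What does so is the balance of forces. By homogeneity of (0.1), the virial of the forces is of order $N^2$, and interior points feel no force. A boundary point should feel a force of order at most $\delta_N^{-s-1}=N^2\delta_N^{n-1}$. At least $c\,\delta_N^{1-n}$ boundary points are then needed to carry the load.

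At corners the force on a single point can be much larger. The work in Section 3 consists in showing that the load still cannot be carried by a few points.

## 2. Preliminaries

Constants $c,C>0$ may depend on $n,a,\Omega$ and on constants in the hypotheses, but not on $N$ or the scale parameters. Finite sets are identified with their counting measures, and densities with the measures they define. We fix $\zeta_0\in C_0^\infty(B(0,2))$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on $B(0,1)$.

### 2.1 Riesz potentials

Set $g(x)=|x|^{-s}$, $U^\nu=g*\nu$ and $D(\nu)=\int U^\nu d\nu$. Let $P$ be the multiple of $(-\Delta)^a$ for which $PU^\nu=\nu$:
$$Pv(x)=\kappa\ \mathrm{pv}\!\int\frac{v(x)-v(y)}{|x-y|^{n+2a}}\,dy,\qquad \kappa>0.\tag{2.1}$$
The following facts are classical, see Landkof [L72, Ch. I, IV] and Silvestre [S07, Sect. 2].

*Representation in a ball.* If $v=U^\nu+\text{const}$ and $B=B(x,r)$, then
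$$v=H_Bv+\int_BG_B(\cdot,y)\,d\nu(y)\quad\text{in }B.\tag{2.2}$$
The Green function satisfies $0\le G_B(y,y')\le g(y-y')$, and $G_B(x,y)\ge cr^{-s}$ for $|y-x|\le r/2$. The value $H_Bv(y)$ is the integral of $v$ against the probability density
$$c_{n,a}\Big(\frac{r^2-|y-x|^2}{|z-x|^2-r^2}\Big)^a|y-z|^{-n},\qquad |z-x|>r.\tag{2.3}$$
For $v\ge0$, this formula gives Harnack's inequality and derivative bounds for $H_Bv$ on smaller concentric balls. Evaluating (2.2) at the center and averaging over $r\in[R/2,R]$, we get
$$v(x)=k_R*v(x)+G_R*\nu(x),\tag{2.4}$$
where $0\le G_R\le g1_{B(0,R)}$ and $G_R\ge cR^{-s}$ on $\overline B(0,R/4)$. Here $k_R$ is a probability density with
$$k_R(z)\le CR^{2a}(R+|z|)^{-n-2a},\qquad k_R(z)\ge cR^{2a}|z|^{-n-2a}\ \text{ for }|z|\ge R.\tag{2.5}$$

*Domination principle.* If $\nu,\nu'\ge0$, $D(\nu)<\infty$, and $U^\nu\le U^{\nu'}$ on $\operatorname{supp}\nu$, then $U^\nu\le U^{\nu'}$ everywhere.

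*Comparison principle.* Let $v$ be bounded, and continuous at each point of the closure of an open set $O$. Assume that $Pv\le0$ in $O$ in the distribution sense, that $v\le0$ outside $O$, and that $\limsup_{x\to\infty}v\le0$ if $O$ is unbounded. Then $v\le0$.

Finally, the Fourier transform gives, for signed $\nu$ of finite energy and $\zeta\in C_0^\infty$,
$$\Big|\int\zeta\,d\nu\Big|\le C\|\zeta\|_{L_2}^{1-a}\|\nabla\zeta\|_{L_2}^{a}\,D(\nu)^{1/2}.\tag{2.6}$$

### 2.2 The equilibrium measure and its weighted boundary values

Let $\Omega$ be a bounded Lipschitz domain. Let $\mu$ minimize $D$ among probability measures on $\overline\Omega$, and set $W=D(\mu)$. By the cone condition all points of $\overline\Omega$ are regular, so
$$u=W-U^\mu$$
is continuous, nonnegative, and zero on $\overline\Omega$. For Fekete sets $X_N$ it is known that
$$N^{-1}X_N\to\mu\ \text{ weakly},\qquad N^{-2}E_N\to W,\tag{2.7}$$
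see [L72, Ch. II] and [BHS19, Th. 4.2.2]. Since $Pu=-\mu$, the measure $\mu$ has in $\Omega$ the smooth positive density
$$\mu(x)=\kappa\int u(y)|x-y|^{-n-2a}\,dy.\tag{2.8}$$

As a substitute at scale $r$ for the boundary value of $d^a\mu$, we use
$$\varphi_r(z)=r^a\int u(y)(r+|y-z|)^{-n-2a}\,dy,\qquad z\in\overline\Omega.\tag{2.9}$$
It changes by at most a bounded factor when $r$ is doubled or $z$ is moved a distance $O(r)$. Moreover,
$$\varphi_r(z)\le Cr^{-a},\qquad \varphi_r(z)\le Cr^a\mu(x)\ \text{ for all }x\in\Omega\cap B(z,r).\tag{2.10}$$

**Lemma 2.1.** *If $\Omega$ has an exterior ball of radius $r_0$ touching at $z\in\partial\Omega$, then $\varphi_{r'}(z)\ge c\,\varphi_r(z)$ for $0<r'\le r\le r_0$, with $c=c(n,a)$.*

*Proof.* Let $B=B(z_0,r)$ be an exterior ball touching at $z$. Then $u=H_Bu$ in $B$. Use (2.4)–(2.5) at $z_0$ with $R=r/2$, together with Harnack's inequality on $B(z_0,r/2)$. This gives $u(z_0)\ge cr^a\varphi_r(z)$. Comparing the kernels (2.3) at $y$ and at $z_0$, we find
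$$u(y)\ge2^{-n}\big(\operatorname{dist}(y,\partial B)/r\big)^a\,u(z_0),\qquad y\in B.$$
Integration over $B\cap B(z,r')$ yields $\varphi_{r'}(z)\ge cr^{-a}u(z_0)$. $\square$

**Proposition 2.2.** *If $\Omega$ is $C^\infty$, then $\mu=\varphi\,d^{-a}1_\Omega$ with $\varphi$ positive and Lipschitz continuous on $\overline\Omega$. Moreover, $\varphi_r(z)\le C$ for all $z\in\overline\Omega$, $r>0$.*

*Proof.* Modulo a smoothing operator, convolution with $g$ is a classical elliptic pseudodifferential operator with symbol $c|\xi|^{-2a}$, of type and factorization index $-a$. For such an operator, Grubb [G15, Th. 4.4 and Prop. 4.1] shows that an element of $H^{-a}(\mathbb R^n)$ supported in $\overline\Omega$, whose image restricts to a function in $C^\infty(\overline\Omega)$, equals $d^{-a}$ times a smooth function near $\partial\Omega$. This applies to $\mu$. Positivity of $\varphi$ on $\partial\Omega$ follows from (2.10) and Lemma 2.1, and the interior is covered by (2.8). The last assertion follows from (2.10), taking $d(x)\ge cr$ when $r$ is small. $\square$

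## 3. The number of boundary charges

In this section $\Omega$ is a bounded Lipschitz domain and $X$ is an $N$-point Fekete set. We write
$$h=U^X-NU^\mu,\qquad h_x=h-g(\cdot-x)\ \text{ for }x\in X.$$

### 3.1 A local upper bound

**Lemma 3.1.** *For $x\in X$, the function $h_x$ attains its minimum over $\mathbb R^n$ at $x$, and $-NW\le h_x(x)\le-W$.*

*Proof.* Put $m_x=h_x(x)$; clearly $m_x\ge-NW$. Moving $x$ within $\overline\Omega$ cannot lower the energy, and $U^\mu=W$ there, so $h_x\ge m_x$ on $\overline\Omega$. Integration against $\mu$ gives $m_x\le-W$. The inequality on $\overline\Omega$ can be written
$$U^{X\setminus\{x\}}\ge(N+m_x/W)\,U^\mu .$$
By domination it holds everywhere. Hence $h_x\ge m_xU^\mu/W\ge m_x$. $\square$

**Proposition 3.2.** *For all $z\in\overline\Omega$ and $r>0$,*
$$\#(X\cap\overline B(z,r))\le1+CNr^{n-a}\varphi_r(z).\tag{3.1}$$

*Proof.* Let $x\in X\cap\overline B(z,r)$ and $R=8r$. Apply (2.4) at $x$, first to $h_x-h_x(x)\ge0$ and then to $u$. Both functions vanish at $x$, so
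$$\sum_{y\in X\setminus\{x\}}G_R(x-y)\le N\,G_R*\mu(x)=N\,k_R*u(x)\le CNr^a\varphi_r(z).$$
Every other point of $X\cap\overline B(z,r)$ contributes at least $cr^{-s}$ to the sum, and $s+a=n-a$. $\square$

### 3.2 A square estimate at the boundary

The next lemma is an inequality of Rellich type. In smooth settings, the fact that the square of a weighted boundary value acts as a pressure is expressed by the identity of Ros-Oton and Serra [RS14]; see Li and Wang [LW26] for equilibrium measures at a flat wall.

Choose a vector field $V\in C_0^\infty$ such that, for all small $t>0$,
$$x+tV(x)\in\Omega,\quad d(x+tV(x))\ge ct\qquad\text{for }x\in\overline\Omega.\tag{3.2}$$
Such a field is obtained by joining the inward directions of the Lipschitz charts with a partition of unity. For $\chi\in C_0^\infty$ with $0\le\chi\le1$, put
$$J(x,y)=\nabla g(x-y)\cdot\big(\chi V(x)-\chi V(y)\big),\qquad I(\chi)=\iint J\,d\mu\,d\mu .$$
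Note that $|J(x,y)|\le Cg(x-y)$.

**Lemma 3.3.** *If $\chi=1$ near a compact set $\Gamma\subset\partial\Omega$, then*
$$\limsup_{r\to0}\int_\Gamma\varphi_r^2\,dS\le C\,I(\chi).\tag{3.3}$$
*In particular, $\varphi_r$ is bounded in $L_2(\partial\Omega)$.*

*Proof.* Let $\mu_t$ be the image of $\mu$ under $x\mapsto x+t\chi(x)V(x)$. It is a probability measure on $\overline\Omega$, where $U^\mu=W$. Taylor's formula therefore gives
$$D(\mu-\mu_t)=D(\mu_t)-W=tI(\chi)+O(t^2).$$
Take $t=C_1r$. By (3.2), if $C_1$ is large and $r$ is small, $\mu_t$ has no mass within distance $2r$ of $\Gamma$.

Let $\{z_k\}$ be a maximal $r$-separated subset of $\Gamma$, and set
$$S=\sum_k\varphi_r(z_k)^2,\qquad \zeta=\sum_k\varphi_r(z_k)\,\zeta_0\big((\cdot-z_k)/r\big).$$
Since $|\Omega\cap B(z_k,r)|\ge cr^n$, (2.10) gives $\int\zeta\,d(\mu-\mu_t)\ge cr^{n-a}S$. The supports of the terms in $\zeta$ have bounded overlap, so (2.6) gives
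$$r^{2n-2a}S^2\le Cr^{n-2a}S\,D(\mu-\mu_t).$$
Thus $r^{n-1}S\le CI(\chi)+O(r)$. Finally $\int_\Gamma\varphi_r^2\,dS\le Cr^{n-1}S$. For the last assertion take $\Gamma=\partial\Omega$. $\square$

### 3.3 The order of growth

**Theorem 3.4.** *Let $\Omega$ be a bounded Lipschitz domain, $n\ge2$, $0<a<1$, and let $X$ be any $N$-point Fekete set.*

$1^\circ$ *There holds $\#(X\cap\partial\Omega)\le CN^{(n-1)/(n-a)}$.*

$2^\circ$ *Let $\Sigma\subset\partial\Omega$ be nonempty and relatively open, and assume that $\Omega$ has an exterior ball of a fixed radius $r_0$ at each point of $\Sigma$. Then there are $c>0$ and $N_0$ such that*
$$\#(X\cap\Sigma)\ge cN^{(n-1)/(n-a)}\qquad\text{for }N\ge N_0.$$

*In particular, (0.3) holds when $\Omega$ is convex, and when $\partial\Omega$ is $C^2$ near at least one point.*

*Proof.* Write $\delta=\delta_N$, so that $N\delta^{n-a}=1$ and $\delta^{1-n}=N^{(n-1)/(n-a)}$.

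$1^\circ$. Cover $\partial\Omega$ by balls of radius $\delta$ with $\delta$-separated centers $z_k\in\partial\Omega$. By (3.1) and Lemma 3.3,
$$\#(X\cap\partial\Omega)\le\sum_k\big(1+C\varphi_\delta(z_k)\big)\le C\delta^{1-n}\int_{\partial\Omega}(1+\varphi_\delta)\,dS\le C\delta^{1-n}.$$

$2^\circ$. Let $\varphi^*=\sup_{r>0}\varphi_r$. By Lemma 2.1 and (2.10), $\varphi^*\le C+C\liminf_{r\to0}\varphi_r$ on $\Sigma$. Lemma 3.3 and Fatou's lemma then give
$$\varphi^*\in L_2(\Sigma).\tag{3.4}$$

*The total force.* Choose $\chi$ with $\operatorname{supp}\chi\cap\partial\Omega\subset\Sigma$, equal to $1$ near a compact set $\Gamma\subset\Sigma$ of positive measure. By Lemma 2.1, $\varphi_r\ge c\varphi_{r_0}\ge c'>0$ on $\Gamma$ for $r\le r_0$. Hence $I(\chi)>0$ by (3.3).

For $x\in X$ let $\xi_x=\nabla U^{X\setminus\{x\}}(x)$. Then
$$2\sum_{x\in X}\xi_x\cdot\chi V(x)=\sum_{x\ne y}J(x,y)=N^2\big(I(\chi)+o(1)\big).$$
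For the last equality, note that $J$ is continuous off the diagonal and bounded by $Cg$. By the two statements in (2.7), pairs near the diagonal contribute arbitrarily little to $N^{-2}E_N$ in the limit, and the remaining pairs are handled by weak convergence.

By minimality, $\xi_x=0$ when $x\in\Omega$. With $Y=X\cap\partial\Omega\cap\operatorname{supp}\chi$ we conclude that, for large $N$,
$$\sum_{x\in Y}|\xi_x|\ge cN^2.\tag{3.5}$$

*The force on one point.* For $x\in Y$, let $r_x$ be the distance to the nearest other point of $X$, and set
$$\Delta_x=\partial\Omega\cap B\big(x,\tfrac12\min\{r_x,\delta\}\big).$$
These sets are disjoint, and they lie in $\Sigma$ for large $N$. Let $z\in\Delta_x$. By (3.1), for $r\ge r_x$ the ball $\overline B(x,r)$ contains at most $CNr^{n-a}\varphi^*(z)$ points of $X$ other than $x$. It follows that
$$1\le CNr_x^{n-a}\varphi^*(z),\qquad |\xi_x|\le CN\varphi^*(z)\int_{r_x}^\infty r^{a-2}\,dr\le CN\varphi^*(z)\,r_x^{a-1}.$$
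If $r_x\le\delta$, multiplication of the two inequalities gives $|\xi_x|\le CN^2\varphi^*(z)^2r_x^{n-1}$. If $r_x>\delta$, the second one gives $|\xi_x|\le CN\varphi^*(z)\delta^{a-1}=CN^2\varphi^*(z)\delta^{n-1}$. Averaging over $z$, we have in both cases
$$|\xi_x|\le CN^2\int_{\Delta_x}(1+\varphi^*)^2\,dS.\tag{3.6}$$

By (3.5) and (3.6), the integral of $(1+\varphi^*)^2$ over $\bigcup_{x\in Y}\Delta_x$ is bounded below by a positive constant. The integrand is independent of $N$ and integrable by (3.4), so the measure of the union is bounded below as well. Each $\Delta_x$ has measure at most $C\delta^{n-1}$, hence $\#Y\ge c\delta^{1-n}$. $\square$

## 4. Potential bounds, separation and covering

### 4.1 Stable configurations

The estimates here will be used both for Fekete sets and for the auxiliary problems in Sections 5 and 6.

A *background* is an integrable function $\rho\ge0$ that is $O(|x|^{-n-2a})$ at infinity and satisfies $\int_{B(x,r)}\rho\le Cr^{n-a}$ for all $x$ and $r\le1$. Then $U^\rho$ is continuous and $O(|x|^{-s})$.

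A *scale function* is a function $\ell\colon\mathbb R^n\to[1,\infty[\,$ with Lipschitz constant at most $1$. We call $\rho$ *subordinate* to $\ell$, with constant $M$, if
$$\int_{B(x,r)}\rho\le M\big(r/\ell(x)\big)^{n-a}\qquad\text{for }r\le\ell(x)/2.\tag{4.1}$$
This holds for instance when $\rho\le C\ell^{-n}$. By dyadic summation it implies
$$\int_{B(x,r)}g(x-y)\rho(y)\,dy\le Cr^a\ell(x)^{a-n}\qquad\text{for }r\le\ell(x)/2.\tag{4.2}$$

For a finite set $X$ we now write $h=U^X-U^\rho$ and $h_x=h-g(\cdot-x)$. We say that $X$ is *stable at level $m\le0$* if $h\ge m$ on $\mathbb R^n$, and for each $x\in X$ the function $h_x$ attains its minimum over $\mathbb R^n$ at $x$, with $h_x(x)\le m$.

**Lemma 4.1.** *Let $X$ be stable at level $m$ for a background satisfying (4.1). There are constants $c_0\le\frac1{12}$ and $C_0,C$, depending only on $n,a,M$, such that the following holds with $B_x=B(x,c_0\ell(x))$.*

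$1^\circ$ *The concentric balls $6B_x$, $x\in X$, are disjoint, and $h-m\le g(\cdot-x)+C\ell(x)^{-s}$ on $3B_x$.*

$2^\circ$ *Define $\hat h=C_0\ell(x)^{-s}$ on $B_x$, and $\hat h=h-m$ outside these balls. Then $\int_{B_x}(h-m)\le\int_{B_x}\hat h$, and*
$$\hat h\le C\ell^{-s}\ \text{ on }\bigcup 3B_x,\qquad P\hat h\le-\rho\ \text{ in }O=\mathbb R^n\setminus\bigcup 2\overline{B}_x.\tag{4.3}$$

$3^\circ$ *There holds $0\le\hat h\le\max\{C\sup\ell^{-s},-m\}$.*

*Proof.* $1^\circ$. Let $v=h_x-h_x(x)\ge0$. Suppose that $y\in X\setminus\{x\}$ and $R=4|x-y|\le\ell(x)/2$. By (2.4) and (4.2),
$$cR^{-s}\le G_R(x-y)\le G_R*\rho(x)\le CR^a\ell(x)^{a-n}.$$
So in all cases $|x-y|\ge c\,\ell(x)$, and we can fix $c_0$.

In $B=6B_x$, formula (2.2) gives $v\le H_Bv$. At the center it gives $H_Bv(x)\le C\ell(x)^{-s}$, by (4.2) and $v(x)=0$. Harnack's inequality shows that $v\le C\ell(x)^{-s}$ on $3B_x$. Now use $h-m\le g(\cdot-x)+v$.

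$2^\circ$. By $1^\circ$, the mean of $h-m\ge0$ over $B_x$ is at most $C\ell(x)^{-s}$. For $y\in O$, the function $|y-\cdot|^{-n-2a}$ varies on $B_x$ by a factor at most $3^{n+2a}$. For large $C_0$ we therefore have
$$P\big(\hat h-(h-m)\big)(y)=-\kappa\sum_{x\in X}\int_{B_x}\frac{\hat h(z)-(h(z)-m)}{|y-z|^{n+2a}}\,dz\le0 .$$
Since $Ph=-\rho$ in $O$, this gives the second part of (4.3). The first part follows from $1^\circ$.

$3^\circ$. Since $\hat h\to-m$ at infinity, this follows by comparison with a constant in $O$. $\square$

The potential is smaller where the background has low but positive density:

**Lemma 4.2.** *In the setting of Lemma 4.1, assume $\hat h\le M$. Let $\theta>0$ and $r\ge1$, and assume that $\rho\ge\theta r^{-a}$ and $\ell\ge\theta r^{a/n}$ on $B(y,2\theta r)$. Then $\hat h\le C r^{-as/n}$ on $B(y,\theta r)$, with $C=C(n,a,M,\theta)$.*

*Proof.* We may assume that $r$ is large. Put
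$$\psi=C_1r^{-as/n}+M\big(1-\zeta_0((\cdot-y)/\theta r)\big).$$
In $B(y,2\theta r)$ we have $P\psi\ge-Cr^{-2a}\ge-\rho$. If $C_1$ is large, (4.3) gives $\hat h\le\psi$ outside $O\cap B(y,2\theta r)$. By comparison, $\hat h\le\psi$ everywhere. $\square$

### 4.2 Fekete sets in smooth domains

Let $\Omega$ be smooth, and dilate by $L=1/\delta_N$. In the dilated picture $d$ denotes the distance to the boundary of $\Omega_L=L\Omega$, and $N\mu$ becomes
$$\rho_L(x)=\varphi(x/L)\,d(x)^{-a}\,1_{\Omega_L}(x).\tag{4.4}$$
This background is subordinate to $\ell=(1+d)^{a/n}$, and also to $\ell\equiv1$, uniformly in $L\ge1$.

**Lemma 4.3.** *A dilated Fekete set is stable for $\rho_L$ at the level $m=\max_xh_x(x)$. With $\ell=(1+d)^{a/n}$, one has $\hat h\le C$ uniformly in $N$.*

*Proof.* Stability follows from Lemma 3.1, since $h\ge h_x\ge h_x(x)$ for each $x$. Let $W_L=\max U^{\rho_L}$, so that $-m\le W_L$. Let $C_1$ be a uniform bound for $\hat h$ on $\bigcup3B_x$. By Lemma 4.1 $3^\circ$ it suffices to show that $-m\le C_1$.

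Suppose not. Then $\tau=(-m-C_1)/W_L$ lies in $\,]0,1[\,$. The function $\psi=-m-\tau U^{\rho_L}$ satisfies $\psi\ge C_1$ and $P\psi\ge-\rho_L$, and $\hat h-\psi\to0$ at infinity. By comparison $\hat h\le\psi$, so $h\le-\tau U^{\rho_L}$ near infinity. This is impossible, because $|x|^sh(x)\to0$ by neutrality, whereas $|x|^sU^{\rho_L}(x)\to N$. $\square$

**Theorem 4.4.** *Let $\Omega$ be bounded and smooth, $n\ge2$, $0<a<1$. For large $N$, every Fekete set $X$ satisfies, with the notation (0.2):*

$1^\circ$ *$|x-y|\ge c\,\ell_N(x)$ for distinct $x,y\in X$.*

$2^\circ$ *$\operatorname{dist}(y,X)\le C\ell_N(y)$ for all $y\in\overline\Omega$.*

$3^\circ$ *$\operatorname{dist}(z,X\cap\partial\Omega)\le C\delta_N$ for all $z\in\partial\Omega$.*

*Proof.* We work in the dilated picture, where $\ell_N$ becomes $\ell$ and $\delta_N$ becomes $1$. Statement $1^\circ$ is contained in Lemma 4.1.

$2^\circ$. Let $y\in\Omega_L$ with $r=d(y)\ge1$. By Lemmas 4.2 and 4.3, $\hat h\le Cr^{-as/n}$ on $B(y,\theta r)$ for a fixed small $\theta$. Suppose that $B(y,R)$ contains no point of $X$, where $R=Kr^{a/n}\le\theta r/4$ and $K\ge1$. Then (2.4), applied to $h-m\ge0$, gives
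$$cR^{2a}r^{-a}\le G_R*\rho_L(y)\le k_R*(h-m)(y)\le Cr^{-as/n}+C(R/r)^{2a}.$$
In the last step we replaced $h-m$ by $\hat h$. This is allowed since the upper bound in (2.5) varies by a bounded factor on each $B_x$.

Now $R^{2a}r^{-a}=K^{2a}r^{-as/n}$, so $c\le CK^{-2a}+Cr^{-a}$. This fails for a fixed large $K$ and all $r\ge r_1$, with $r_1$ a constant. The remaining points of $\overline\Omega_L$ are within distance $r_1$ of a point of $\Omega_L$ with $d=r_1$. Enlarging $K$, we obtain $\operatorname{dist}(\cdot,X)\le K\ell$ on $\overline\Omega_L$.

$3^\circ$. Let $\mathbf n$ be the interior normal at $z\in\partial\Omega_L$, and put $t(x)=(x-z)\cdot\mathbf n$. For a small $\varepsilon\in\,]0,1[\,$ to be fixed below, let $x_0$ minimize $t(x)+\varepsilon|x-z|$ over $X'=X\cap B(z,\sqrt L)$. On $X'$ we have $t\ge-C$, and by $2^\circ$ the minimum is at most $2K$. Thus
$$|x_0-z|\le C/\varepsilon,\qquad t(x_0)\le2K,\qquad t(x)-t(x_0)\ge-\varepsilon|x-x_0|\ \text{ for }x\in X'.$$
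Fix $R$, independent of $\varepsilon$, with $K(2K+R+2)^{a/n}\le R/2$. For large $L$, the point $x_0+R\mathbf n$ lies in $\Omega_L$ and has $d\le2K+R+1$. By $2^\circ$ there is then an $x_1\in X'$ with $t(x_1)-t(x_0)\ge R/2$ and $|x_1-x_0|\le2R$.

By Propositions 3.2 and 2.2, $B(x_0,r)$ contains at most $Cr^{n-a}$ other points of $X$. So the sum of $|x-x_0|^{-s-1}$ over $X\setminus\{x_0\}$ is at most $C$, and the sum over $X\setminus X'$ is at most $CL^{(a-1)/2}$. Consequently
$$\mathbf n\cdot\nabla U^{X\setminus\{x_0\}}(x_0)=s\sum_{x\ne x_0}\frac{t(x)-t(x_0)}{|x-x_0|^{s+2}}\ge cR^{-s-1}-C\varepsilon-CL^{(a-1)/2}.$$
This is positive for a fixed small $\varepsilon$ and large $L$. Interior points feel no force, so $x_0\in\partial\Omega_L$. $\square$

## 5. Additivity of the jellium energy

### 5.1 Ground states with a free number of points

For a finite set $X\subset\mathbb R^n$ and a difference $\rho$ of backgrounds, define
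$$F(X,\rho)=E(X)-2\sum_{x\in X}U^\rho(x)+D(\rho)=\sum_{x\in X}h_x(x)-\int h\rho .\tag{5.1}$$
For a background $\rho$, let $\mathcal E(\rho)=\inf_XF(X,\rho)$, with no restriction on the number or position of the points. This is the grand-canonical jellium energy; see Lewin [L22] for a survey. Minimizers are called *ground states*; for $\rho=0$ we use only the empty set. Dilation gives
$$\mathcal E(\tau^n\rho(\tau\,\cdot))=\tau^s\mathcal E(\rho).\tag{5.2}$$

**Lemma 5.1.** *Let $\rho$ and $\omega$ be backgrounds.*

$1^\circ$ *Ground states for $\rho$ exist. They are stable at level $0$ and lie in $\operatorname{supp}\rho$.*

$2^\circ$ *If $|f|$ is a background, then $\mathcal E(\rho+|f|)\le F(X,\rho+f)$ for every $X$.*

$3^\circ$ *With the supremum taken over the potentials $h$ of ground states for $\rho+t\omega$, $0<t\le1$,*
$$0\le\mathcal E(\rho)-\mathcal E(\rho+\omega)\le2\sup\int h\,\omega.\tag{5.3}$$

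*Proof.* $1^\circ$. Since $U^\rho$ is continuous and vanishes at infinity, there is a minimizer among the sets with at most $k$ points. Removing a point $x$ changes $F$ by $-2h_x(x)$, so $h_x(x)\le0$. For the point farthest from the origin this gives
$$(\#X-1)(2|x|)^{-s}\le U^\rho(x)\le C|x|^{-s}.$$
So $\#X$ is bounded independently of $k$, and ground states exist.

Adding a point $y$ changes $F$ by $2h(y)$, so $h\ge0$. Moving a point shows that $x$ minimizes $h_x$. If $x\notin\operatorname{supp}\rho$, then $Ph_x(x)=0$, so by (2.1) $h_x$ is constant. This forces $\rho=0$.

$2^\circ$. Let $\Pi$ be a Poisson process of intensity $\omega$, and let $\rho'$ be a difference of backgrounds. The expectation of $E(\Pi)$ is $D(\omega)$. Expanding (5.1), we see that the expectation of $F(X\cup\Pi,\rho'+\omega)$ equals $F(X,\rho')$. Take $\rho'=\rho+f$ and $\omega=|f|-f$.

$3^\circ$. The same identity with $\rho'=\rho$ gives the first inequality. If $X$ is a ground state for $\rho+t\omega$ and $0<\varepsilon\le t$, then
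$$\mathcal E(\rho+(t-\varepsilon)\omega)\le F(X,\rho+(t-\varepsilon)\omega)=\mathcal E(\rho+t\omega)+2\varepsilon\int h\omega+\varepsilon^2D(\omega).$$
Sum over $t=\varepsilon,2\varepsilon,\dots,1$, and let $\varepsilon\to0$. $\square$

If $\rho$ is subordinate to $\ell\equiv1$, Lemma 4.1 shows that ground states are uniformly separated, and that
$$0\le h\le C+\sum_{x\in X}g(\cdot-x)1_{B_x}.\tag{5.4}$$
The means of $h$ over balls of radius $\ge1$ are then bounded. Comparing two backgrounds $\rho,\rho'\le M$ with their maximum by (5.3), we obtain
$$|\mathcal E(\rho)-\mathcal E(\rho')|\le C(M)\int\sup_{B(x,1)}|\rho-\rho'|\,dx.\tag{5.5}$$

### 5.2 Cutting and gluing

Let $A_0,\dots,A_J$ be closed sets with mutual distances at least $10\lambda$, such that $\Lambda=\mathbb R^n\setminus A_0$ is bounded. Put $Z=\mathbb R^n\setminus\bigcup_jA_j$. Let $\rho_j$ be a background with compact support in $A_j$, and let $\rho=\sum_j\rho_j$.

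**Proposition 5.2.** *There are constants $C_*,C$, depending only on $n,a$, with the following property. Assume that for each $\rho'\in\{\rho,\rho_0,\dots,\rho_J\}$ and each background $\omega\le C_*\varepsilon\lambda^{-2a}$, all ground state potentials for $\rho'+\omega$ have mean at most $\varepsilon$ over every ball of radius $\lambda$. Then*
$$\Big|\mathcal E(\rho)-\sum_j\mathcal E(\rho_j)\Big|\le C\varepsilon^2\mathcal R,\qquad \mathcal R=\int_\Lambda\big(\lambda+\operatorname{dist}(x,Z)\big)^{-2a}dx.\tag{5.6}$$

*Proof.* Write $f^\sharp(x)=\sup_{B(x,\lambda)}|f|$. By Fubini's theorem, each of the potentials in the hypothesis satisfies
$$\int h\,|f|\le\varepsilon\int f^\sharp.\tag{5.7}$$

*Cutting off a potential.* Let $d_j=\operatorname{dist}(\cdot,A_j)$. Choose smooth functions $0\le\chi_j\le1$ with $\chi_j=1$ for $d_j\le2\lambda$, $\chi_j=0$ for $d_j\ge3\lambda$, and $|\nabla^k\chi_j|\le C\lambda^{-k}$. Let $X$ be a ground state for $\rho$ or for $\rho_j$, with potential $h$, and put $X_j=X\cap A_j$. By (2.1),
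$$P(\chi_jh)=X_j-\rho_j-f_j,\qquad f_j(x)=\kappa\ \mathrm{pv}\!\int\frac{(\chi_j(y)-\chi_j(x))\,h(y)}{|x-y|^{n+2a}}\,dy.\tag{5.8}$$

The part of the integral with $|x-y|<\lambda/2$ vanishes unless $\frac32\lambda\le d_j(x)\le\frac72\lambda$. In that case $Ph=0$ in $B(x,\frac32\lambda)$. Since $h\ge0$, (2.3) then gives $|\nabla^kh|\le C\varepsilon\lambda^{-k}$ on $B(x,\lambda)$, so this part is $O(\varepsilon\lambda^{-2a})$. To the remaining part we apply (5.7). The result is
$$f_j^\sharp(x)\le C\varepsilon\int 1_{S_j}(x,y)\,(\lambda+|x-y|)^{-n-2a}\,dy,$$
where $S_j$ is the set of pairs $(x,y)$, not both in $A_j$, with $\min\{d_j(x),d_j(y)\}<5\lambda$.

A pair belongs to at most two of the sets $S_j$. If it belongs to one of them, then one of its points lies in $\Lambda$, and the segment joining the points meets $Z$. Hence
$$\sum_j|f_j|\le C_*\varepsilon\lambda^{-2a},\qquad \sum_j\int f_j^\sharp\le C\varepsilon\mathcal R,\tag{5.9}$$
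which fixes $C_*$. Moreover $f_j=O(|x|^{-n-2a})$, so $|f_j|$ is a background. The function $\chi_jh$ is the potential of $X_j-\rho_j-f_j$, since the difference is annihilated by $P$ and vanishes at infinity.

*Lower bound.* Take a ground state $X$ for $\rho$. By the second formula in (5.1),
$$\sum_jF(X_j,\rho_j+f_j)=\mathcal E(\rho)-\sum_j\int\chi_jhf_j.$$
By Lemma 5.1 and (5.7),
$$F(X_j,\rho_j+f_j)\ge\mathcal E(\rho_j+|f_j|)\ge\mathcal E(\rho_j)-2\varepsilon\int f_j^\sharp.$$
Together with (5.7) and (5.9), this gives $\mathcal E(\rho)\ge\sum_j\mathcal E(\rho_j)-C\varepsilon^2\mathcal R$.

*Upper bound.* Take ground states $X_j$ for $\rho_j$, with potentials $h_j$, and define $f_j$ by (5.8) using $h_j$. Put $X=\bigcup X_j$ and $f=\sum f_j$. Then $H=\sum\chi_jh_j$ is the potential of $X-\rho-f$, so
$$F(X,\rho+f)=\sum_j\mathcal E(\rho_j)-\int Hf.$$
A ball of radius $\lambda$ meets the support of at most one $\chi_j$, so $H$ also satisfies (5.7). By Lemma 5.1,
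$$\mathcal E(\rho)\le\mathcal E(\rho+|f|)+2\varepsilon\int f^\sharp\le F(X,\rho+f)+2\varepsilon\int f^\sharp\le\sum_j\mathcal E(\rho_j)+C\varepsilon^2\mathcal R.\qquad\square$$

**Corollary 5.3.** *For each $M$ there are constants $\lambda\ge1$ and $\varepsilon$ such that (5.6) holds whenever $\rho\le M$.*

*Proof.* Let $\varepsilon$ be the bound on the means given by (5.4) for backgrounds $\le M+1$. Choose $\lambda\ge1$ with $C_*\varepsilon\lambda^{-2a}\le1$. $\square$

**Proposition 5.4.** *Let $a\ge\frac12$ and $Q_R=[0,R]^n$. There is a constant $e=e(n,s)<0$ such that*
$$|\mathcal E(1_{Q_R})-eR^n|\le CR^{n-1}\log R\qquad\text{for }R\ge2.\tag{5.10}$$

*Proof.* For $S\gg R$, fill $Q_S$ with a grid of cubes $A_j$ of side $R$, separated by gaps $10\lambda$. Let $A_0=\{\operatorname{dist}(\cdot,Q_S)\ge10\lambda\}$ and $\rho_0=0$. Remove the background outside the cubes by (5.5), and apply Corollary 5.3. Since $2a\ge1$, and $|\mathcal E(1_{Q_R})|\le CR^n$ by (5.5), we get
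$$|S^{-n}\mathcal E(1_{Q_S})-R^{-n}\mathcal E(1_{Q_R})|\le C\big(R^{-1}\log R+R/S\big).$$
Letting $S\to\infty$ and then $R\to\infty$ shows that the limit $e$ exists, and (5.10) follows. For integer $R$, put one independent uniformly distributed point in each unit cube. The expectation of $F$ is $-R^nD(1_{Q_1})$, so $e<0$. $\square$

## 6. The third term of the energy

**Hypothesis 6.1.** *The domain $\Omega$ is bounded and smooth, $n\ge2$, and $\sqrt{n(n-2)}<s\le n-1$.*

With $q=1+s/n$ and $p=2-1/(n-a)$, the condition on $s$ says that $a\ge\frac12$ and $aq<1$. Then $\mu^q$ is integrable and $p<q$. The Coulomb case $s=n-1$ is always included.

We use $\rho_L$ from (4.4), now for real $L$. Recall that $d$ is the distance to $\partial\Omega_L$, on both sides of the boundary.

### 6.1 The interior

**Lemma 6.2.** *Put $\rho^t=\rho_L1_{\{d\ge t\}}$. There is a $\gamma>0$ such that for large $T$ and all $L\ge T$,*
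$$\Big|\mathcal E(\rho^T)-e\int(\rho^T)^q\Big|\le CL^{n-1}T^{-\gamma}\log T.\tag{6.1}$$

*Proof.* We remove one dyadic shell at a time. Let $T\le t\le CL$, $\ell=t^{a/n}$ and $R=(t/\ell)^{1/2}$. When lengths are measured in units of $\ell$, the background $\rho^t$ is bounded by a fixed constant. So (5.5) and Corollary 5.3 apply, with a fixed $\lambda$. By (5.2), the unit of energy per volume is $\ell^{-s-n}=t^{-aq}$.

Let $A_0$ be the complement of $\{x\in\Omega_L\mid t-10\lambda\ell<d<2t\}$, with $\rho_0=\rho^{2t}$. From a grid of cubes of side $R\ell$ with gaps $10\lambda\ell$, let $A_1,\dots,A_J$ be those contained in $\{x\in\Omega_L\mid t\le d\le2t-10\lambda\ell\}$.

Any set $\{x\in\Omega_L\mid t_1\le d\le t_2\}$ has volume at most $CL^{n-1}(t_2-t_1)$. Hence the $\ell$-neighborhood of the uncovered part of the shell $\{t\le d<2t\}$ has volume at most $CL^{n-1}t\,(R^{-1}+R\ell/t)$. We remove the background from the uncovered part by (5.5), and separate the pieces by Corollary 5.3.

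On each cube, $\rho_L$ has relative oscillation $O(R\ell/t)$. We replace it by a constant using (5.5), and then use (5.2) and (5.10). Altogether,
$$\Big|\mathcal E(\rho^t)-\mathcal E(\rho^{2t})-e\int_{t\le d<2t}\rho_L^q\Big|\le CL^{n-1}t^{1-aq}\Big(\frac{\log R}R+\frac{R\ell}t\Big)\le CL^{n-1}t^{-\gamma}\log t,$$
where
$$\gamma=aq+\tfrac12\big(1-\tfrac an\big)-1=2a-\tfrac{2a^2}n-\tfrac a{2n}-\tfrac12.$$
This is a concave function of $a$. It equals $\frac12-\frac3{4n}>0$ at $a=\frac12$ and $\frac32-\frac5{2n}>0$ at $a=1$, so $\gamma>0$. Now sum over $t=2^kT$. $\square$

### 6.2 The boundary layer

Let $T$ be large, $T\le L^{1/4}$, and from now on set $\lambda=T^{a/2}$.

Take a maximal $\sqrt L$-separated subset of $\partial\Omega_L$ and the associated Voronoi partition. Each part is a graph of slope $O(L^{-1/2})$ over a tangent plane. Lift from that plane a grid of $(n-1)$-cubes of side $T$ with gaps $20\lambda$, and keep the lifted cubes at distance at least $20\lambda$ from all other parts. Call them $\Gamma_1,\dots,\Gamma_J$. With $\mathbf n$ the interior normal, set
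$$A_j=\{z+t\,\mathbf n(z)\mid z\in\Gamma_j,\ |t|\le T\},\qquad A_0=\{d\ge T+10\lambda\},\qquad \rho_j=\rho_L1_{A_j}.$$
The construction has the following properties.

(i) The sets $A_0,\dots,A_J$ have mutual distances at least $10\lambda$.

(ii) For $j\ge1$, $A_j$ is the image of $[0,T]^{n-1}\times[-T,T]$ under a map $\Phi_j$ that changes distances by a factor $1+O(L^{-1/2})$ and satisfies $d(\Phi_j(x))=|x_n|$.

(iii) The part of $\partial\Omega_L$ within distance $2$ of $\partial\Omega_L\setminus\bigcup\Gamma_j$ has measure at most $CL^{n-1}\lambda/T$. Indeed, the fraction lost at the Voronoi walls is $O(T/\sqrt L)=O(1/T)$.

The bound (5.4) would give an error of at least order $L^{n-1}$ in (5.6) when $a=\frac12$. We need the potentials to be small on average.

**Lemma 6.3.** *There is a $\beta>0$ such that, for large $T$, the hypothesis of Proposition 5.2 holds for this decomposition with $\varepsilon=C\lambda^{-\beta}$.*

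*Proof.* For large $T$ we have $C_*\varepsilon\lambda^{-2a}\le\lambda^{-a}$. It therefore suffices to consider a ground state for $\rho'+\omega$, where $\omega\le\lambda^{-a}$ and $\rho'$ is $\rho_0$, or $\rho_j$ with $j\ge1$, or $\sum_{j\ge0}\rho_j$. In the three cases let $\Gamma=\emptyset$, $\Gamma_j$, $\bigcup\Gamma_j$, respectively. With $0<\beta\le\min\{as/n,\frac12\}$, set
$$\sigma=\min\{1+\operatorname{dist}(\cdot,\Gamma),\lambda\},\qquad \ell=\sigma^{a/n},\qquad w=\sigma^{-\beta}.$$
On the boundary cells present in $\rho'$ we have $\operatorname{dist}(\cdot,\Gamma)=d$, so $\rho'+\omega$ is uniformly subordinate to $\ell$. Thus $\hat h\le C$ by Lemma 4.1. We claim that for small $\beta$,
$$\hat h\le Cw.\tag{6.2}$$
This suffices, because the mean of $h$ over $B(x,\lambda)$ is then at most $C$ times the mean of $w$ over $B(x,2\lambda)$, which is $O(\lambda^{-\beta})$.

For $\Gamma=\emptyset$, (6.2) follows from Lemma 4.1 $3^\circ$. Let $\Gamma\neq\emptyset$. The constants below do not depend on $\beta$.

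For $z\in\Gamma$ and $1\le\varrho\le\lambda$, property (ii) provides a ball $B'_z\subset B(z,\varrho/2)$ of radius $c\varrho$ whose double lies in $\operatorname{supp}\rho'\cap\{c\varrho\le d\le\varrho\}$. By Lemma 4.2,
$$\hat h\le C\varrho^{-as/n}\quad\text{on }B'_z.\tag{6.3}$$

Let $S=\sup\hat h/w$, and suppose that $S$ exceeds a sufficiently large constant. By (4.3), and since $\hat h$ is bounded and vanishes at infinity, the supremum is attained at a point $y\in O$ with $r=\operatorname{dist}(y,\Gamma)\ge2$. Put $\varrho=\min\{r,\lambda\}$, so that $\varrho\le\sigma(y)\le2\varrho$.

Choose $\varepsilon_0=C\varrho^{-as/n}$ so that it bounds $\hat h$ on the balls $B'_z$ and on $B(y,\frac34r)\cap\bigcup3B_x$. As $S$ is large, $\varepsilon_0\le\frac12Sw(y)$. The function $v=\max\{\hat h,\varepsilon_0\}$ is continuous in $B(y,\frac34r)$. For every ball $B\subset B(y,r/2)$ centered at $y$, comparison in $B\cap O$ gives $\hat h\le H_Bv$. Averaging over the radius, we find
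$$0\le\int k_{r/2}(y-x)\big(v(x)-Sw(y)\big)\,dx.\tag{6.4}$$

We have $v\le S\max\{w,w(y)\}$ everywhere, and $v\le\frac12Sw(y)$ on the balls $B'_z$. Let $\{z_k\}$ be a maximal $\varrho$-separated subset of $\Gamma$. The set where $w>w(y)$ is covered by the balls $B(z_k,2\varrho)$, and
$$\int_{B(z_k,2\varrho)}\Big(\frac w{w(y)}-1\Big)_+dx\le\int_{B(z_k,2\varrho)}\Big(\big(\tfrac{2\varrho}d\big)^\beta-1\Big)dx\le C\beta\varrho^n.$$
Put $\alpha_k=r^{2a}|y-z_k|^{-n-2a}$. By (2.5), the kernel in (6.4) is at most $C\alpha_k$ on $B(z_k,2\varrho)$, and at least $c\alpha_k$ on $B'_{z_k}$. The latter balls are disjoint. So the integral in (6.4) is at most
$$Sw(y)\,\varrho^n\,(C\beta-c)\sum_k\alpha_k .$$
This is negative for small $\beta$, a contradiction. Hence (6.2) holds. $\square$

### 6.3 The expansion

Define the half-space cell energies
$$b_R=R^{1-n}\Big(\mathcal E(x_n^{-a}1_{Q_R})-e\int_{Q_R}x_n^{-aq}\,dx\Big).\tag{6.5}$$

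**Theorem 6.4.** *Assume Hypothesis 6.1. The limit $b=\lim_{R\to\infty}b_R$ exists and depends only on $n,s$. There is an $\eta>0$ such that*
$$E_N=WN^2+e\,N^{q}\int_\Omega\mu^{q}\,dx+b\,N^{p}\int_{\partial\Omega}\varphi^{p}\,dS+O(N^{p-\eta}).$$

*Proof.* The value of $\eta>0$ may decrease during the proof.

*Separating the cells.* By (5.4), ground state potentials for backgrounds $\le\rho_L$ satisfy
$$\int_{B(y,1)}h\rho_L\le C(1+d(y))^{-a}.\tag{6.6}$$
By (5.3) and (iii), removing $\rho_L$ from $Z$ therefore changes $\mathcal E$ by at most $CL^{n-1}\lambda T^{-a}=CL^{n-1}T^{-a/2}$. The same bound holds for $\int_Z\rho_L^q$. The same argument in a half-space gives $|b_R|\le CR^{1-a}$ for $R\ge1$.

Since $2a\ge1$, we have $\mathcal R\le CL^{n-1}\log T$ in (5.6). Lemma 6.3 and Proposition 5.2 separate the pieces with an error $CL^{n-1}\lambda^{-2\beta}\log T$. The piece $\rho_0$ is covered by Lemma 6.2.

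*Flattening the cells.* Let $j\ge1$, and let $\varphi_j$ be the value of $\varphi$ at a point of $L^{-1}\Gamma_j$. By (ii), $\rho_j$ is the image under $\Phi_j$ of $(1+O(L^{-1/2}))\,\varphi_jx_n^{-a}1_{Q_T}$. Ground states for $\rho_j$ and for $\varphi_jx_n^{-a}1_{Q_T}$ are uniformly separated and lie in the respective supports. For these sets, each of the three terms in the first formula of (5.1) is $O(T^{2n})$. Transporting them by $\Phi_j^{\pm1}$, we get
$$\mathcal E(\rho_j)=\mathcal E(\varphi_jx_n^{-a}1_{Q_T})+O(T^{2n}L^{-1/2}),$$
and likewise for the integrals of the $q$-th powers. Put $\tau_j=\varphi_j^{1/(n-a)}$, so that $\tau_j^{s+n-1}=\varphi_j^p$. Using (5.2), we arrive at
$$L^{1-n}\Big(\mathcal E(\rho_L)-e\int\rho_L^q\Big)=\sum_{j\ge1}\Big(\frac TL\Big)^{n-1}\varphi_j^p\,b_{\tau_jT}+O\big(T^{-\eta}+T^{2n}L^{-1/2}\big).\tag{6.7}$$
By (ii) and (iii),
$$\sum_{j\ge1}(T/L)^{n-1}\varphi_j^p=\int_{\partial\Omega}\varphi^p\,dS+O(\lambda/T).$$

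*Existence of $b$.* Take $\Omega$ to be the unit ball, where all $\tau_j$ equal one constant $\tau$. As $|b_{\tau T}|\,\lambda/T\le CT^{-a/2}$, the right-hand side of (6.7) is $c\,b_{\tau T}+O(T^{-\eta}+T^{2n}L^{-1/2})$ with a fixed $c>0$. The left-hand side does not depend on $T$. Letting $L\to\infty$, we get $|b_{\tau T}-b_{\tau T'}|\le CT^{-\eta}$ for $T'>T$. Hence $b_R=b+O(R^{-\eta})$.

For general $\Omega$, insert this in (6.7) and choose $T=L^{1/(8n)}$. With $t=L^{n-a}$, we have $\mathcal E(t\mu)=L^s\mathcal E(\rho_L)$ and $L^{s+n-1}=t^p$. Thus
$$\mathcal E(t\mu)=e\,t^q\int_\Omega\mu^q\,dx+b\,t^p\int_{\partial\Omega}\varphi^p\,dS+O(t^{p-\eta}).\tag{6.8}$$

*Fixing the number of points.* Put $E'_k=E_k-Wk^2$. Adding a random point with law $\mu$ shows that $E_{k+1}\le E_k+2kW$, so $E'_k$ is decreasing in $k$. For a $k$-point set $X\subset\overline\Omega$,
$$F(X,t\mu)=E(X)-Wk^2+W(k-t)^2.$$
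Hence $E'_N\ge\mathcal E(N\mu)$.

Conversely, if a ground state for $t\mu$ has $k$ points, then $E'_k\le\mathcal E(t\mu)$. Its potential satisfies $W(k-t)=\int h\,d\mu$. In the dilated picture (6.6) gives $\int h\rho_L\le Ct$, which means that
$$k-t\le CL^s=Ct^{s/(n-a)}.$$
Take $t=N-CN^{s/(n-a)}$, noting that $s<n-a$. Then $k\le N$, so
$$\mathcal E(N\mu)\le E'_N\le E'_k\le\mathcal E(t\mu).$$
Replacing $t$ by $N$ in (6.8) gives an error $O(N^{s/n+s/(n-a)})$. Since $s\le n-1$, this exponent is less than $p=(n-1+s)/(n-a)$. $\square$

**Example 6.5.** For Coulomb charges on the unit disc, $\mu=\frac1{2\pi}(1-|x|^2)^{-1/2}$ and $W=\pi/2$. By Theorems 3.4 and 4.4, for large $N$ every ground state has between $cN^{2/3}$ and $CN^{2/3}$ charges on the rim, and every gap between consecutive rim charges lies between $cN^{-2/3}$ and $CN^{-2/3}$. With ordered pairs as in (0.1),
$$E_N=\frac\pi2N^2+\sqrt{\frac2\pi}\;e\,N^{3/2}+\frac{b}{2\pi^{1/3}}\,N^{4/3}+O(N^{4/3-\eta}).$$
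The constants $e$ and $b$ are the same for all smooth plates. They are defined by (5.10) and (6.5). We have shown that $e<0$; we do not evaluate $b$ or prove that it is nonzero.
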